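# Path-connectedness for commuting diffeomorphisms in dimension one, without loss of regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of $\mathbb Z^d$ actions by $C^r$ diffeomorphisms of the interval is path-connected in the $C^r$ topology, for every $r=2,3,\dots,\infty$. We also prove that the space of $\mathbb Z^d$ actions by $C^2$ diffeomorphisms of the circle is path-connected in the $C^2$ topology.

## 1. Introduction

All diffeomorphisms in an action preserve orientation. For $V=[0,1]$ or $V=S^1=\mathbb R/\mathbb Z$, let $\mathcal R_d^r(V)$ be the space of commuting $d$-tuples $(f_1,\dots,f_d)$ of $C^r$ diffeomorphisms of $V$, with the $C^r$ topology. We regard these tuples as actions of $\Gamma=\mathbb Z^d$, not necessarily faithful.

### Previous results

The best results known to me for $d\ge2$ are the following. References are quoted from memory.

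* Navas [N1] proved that $\mathcal R^1_d(V)$ is path-connected.
* Bonatti and Eynard-Bontemps [BE] proved that $\mathcal R_d^\infty([0,1])$ is connected, by showing that the path component of the trivial action is dense.
* In the source paper, Eynard-Bontemps and Navas [EN1] proved that any two $C^2$ actions on $V$ are joined by a path of $C^{1+\mathrm{ac}}$ actions (Theorem A), and that $\mathcal R_d^2([0,1])$ is connected (Theorem B). They leave path-connectedness in class $C^2$ open, saying that it "seems to be a very hard problem".
* The same authors later proved that $\mathcal R_d^{1+\mathrm{ac}}(V)$ is path-connected [EN2].

To my knowledge, path-connectedness was not known for any $r\ge2$, on either manifold.

### New results

**Theorem 1.** *For every $d\ge1$ and every $r\in\{2,3,\dots,\infty\}$, the space $\mathcal R_d^r([0,1])$ is path-connected.*

**Theorem 2.** *For every $d\geq1$, the space $\mathcal R_d^2(S^1)$ is path-connected. More precisely:*

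(a) *For every $r\in\{2,3,\dots,\infty\}$, a $C^r$ action all of whose rotation numbers are rational is joined in $\mathcal R^r_d(S^1)$ to an action by rotations.*

(b) *If a $C^2$ action has an element with irrational rotation number, there is a continuous path $(h_s)_{s\in[0,1)}$ in $\mathrm{Diff}^2_+(S^1)$, with $h_0=\mathrm{id}$, such that each $h_sf_ih_s^{-1}$ converges in $C^2$ to a rotation as $s\to1$.*

Actions by rotations form a torus, so (a) and (b) imply the first assertion of Theorem 2.

The case $r=2$ strengthens both main theorems of [EN1]. The case $r=\infty$ upgrades [BE] from connectedness to path-connectedness. I make no claim about local path-connectedness, or about circle actions with an irrational rotation number when $r\ge3$.

### Classical tools

**Szekeres–Kopell theorem** ([S], [K]; see [N3, §4.1]). A $C^2$ diffeomorphism $g$ of $[p,q)$ without fixed points in $(p,q)$ is the time-one map of a $C^1$ vector field on $[p,q)$ that does not vanish in $(p,q)$. Every $C^1$ diffeomorphism of $[p,q)$ commuting with $g$ belongs to this flow.

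**Denjoy theory** (see [H], [N3]). Let $f$ be a $C^2$ circle diffeomorphism, identified with a lift, whose rotation number is irrational with convergents $p_n/q_n$. Let $I_n(x)$ be the arc between $x$ and $f^{q_n}(x)-p_n$. We only use $n\geq2$.

* The map $f$ is topologically conjugate to a rotation (Denjoy), and is ergodic for Lebesgue measure (Herman, Katok).
* The oscillation of $\sum_{k<q_n}\phi\circ f^k$ is at most $2\operatorname{var}\phi$ (Denjoy–Koksma).
* The arcs $f^kI_n(x)$ with $0\le k<q_{n+1}$ have disjoint interiors. Those with $0\le k<2q_{n+1}$ cover the circle.

The decomposition in §2.1 comes from [BE] and [EN1]. Lemma 4 is a version, along the whole fixed set, of the formal generating vector field used by Takens. Section 3 adapts the reduction to the interval in [EN1]. The geometric averaging in §4 is due to Navas [N1, N2].

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$.

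## 2. The interval

Fix an action in $\mathcal R_d^r([0,1])$. Let $P$ be its set of common fixed points. Let $Z\subset P$ be the closed set where every $f_i$ has the $r$-jet of the identity. We write $\exp Y$ for the time-one map of a vector field $Y$.

**Proposition 3.** *There are $C^r$ vector fields $Y_1,\dots,Y_d$ with commuting flows, vanishing on $P$ and with zero $r$-jet on $Z$, and a path in $\mathcal R_d^r([0,1])$ from $(f_i)$ to $(\exp Y_i)$ along which the $r$-jets at points of $P$ are constant. If $Z=\emptyset$, the $Y_i$ are constant multiples of one vector field.*

Theorem 1 follows by continuing with the path $(\exp((1-s)Y_i))_i$. The jets at points of $Z$ remain those of the identity along both paths.

The Szekeres field may fail to be $C^2$. We therefore construct a $C^r$ field that generates the action only approximately, and deform the action in the time coordinate of that field.

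We use the following elementary fact.

**Gluing principle.** Let $K\subset[0,1]$ be closed. Suppose that $v$ vanishes on $K$, is $C^k$ off $K$, and satisfies $D^jv(x)\to0$ as $\operatorname{dist}(x,K)\to0$ for $0\le j\le k$. Then $v$ is $C^k$, with zero $k$-jet on $K$.

Indeed, let $p\in K$ and $x\notin K$. Apply the mean value theorem between $x$ and the nearest point of $K$ in the direction of $p$. This gives $D^jv(x)=o(|x-p|)$ for $j<k$, and the claim follows by induction.

### 2.1. Relative translation numbers

Let $J$ be a component of $[0,1]\setminus P$. Any $g\in\Gamma$ that is nontrivial on $J$ has no fixed point in $J$. Otherwise, take $c\in J\cap\partial\operatorname{Fix}(g)$ and $h\in\Gamma$ moving $c$. The map $g$ fixes all the points $h^n(c)$, so it preserves the component of $\{x:h(x)\ne x\}$ containing $c$. By Szekeres–Kopell, $g$ is the identity on that component, a contradiction.

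Apply Szekeres–Kopell at an endpoint $p$ of $J$. Each $\gamma\in\Gamma$ acts on $J$ as the time-$\tau_J(\gamma)$ map of a $C^1$ field $X$, where $\tau_J:\Gamma\to\mathbb R$ is a nonzero homomorphism. Its signs record the directions in which elements move points, and they determine it up to a scalar. In particular, the two endpoints give proportional homomorphisms.

Suppose that $p\notin Z$. Then $p$ is isolated in $P$. Let $l$ be the least order at which the jet at $p$ of some element differs from that of the identity.

* If $l=1$, then $\log D\gamma(p)=DX(p)\,\tau_J(\gamma)$, with $DX(p)\neq0$.
* If $l\ge2$, then $DX(p)=0$, so $(\gamma(x)-x)/X(x)\to\tau_J(\gamma)$ as $x\to p$. Taking ratios shows that $\tau_J$ is proportional to $\gamma\mapsto D^l\gamma(p)$.

Thus components adjacent at $p$ have proportional homomorphisms.

Within a component $B$ of $[0,1]\setminus Z$, any two intervals $J$ are linked by a finite chain of adjacent ones. Their homomorphisms are therefore proportional to a single $\tau_B$. Normalize it so that
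$$|\tau_B(f_i)|\le1\ \text{ for all } i,\qquad \tau_B(f_{i(B)})=1\ \text{ for some } i(B).$$
Define $f=f_{i(B)}$ on each $B$, and $f=\mathrm{id}$ on $Z$. By the gluing principle, $f$ is a $C^r$ diffeomorphism. It commutes with the action, and $\operatorname{Fix}(f)=P$. Put $\Delta=f-\mathrm{id}$.

**Uniformity convention.** In the rest of §2, constants may depend on the action and on the order of differentiation. They do not depend on the point, on $J$, or on the deformation parameter. The notation $o(y^j)$ means a quantity bounded in absolute value by $\omega(y)y^j$, where $\omega$ is bounded and nondecreasing, tends to $0$ at $0$, and is uniform in the same sense.

### 2.2. An approximate generator

**Lemma 4.** *There is a continuous function $a>0$ on $[0,1]$ such that $Y=a\Delta$ is $C^r$ and, for every integer $k$ with $2\le k\le r$,*
$$\int_x^{f(x)}\frac{dz}{Y(z)}=1+o(|\Delta(x)|^{k-1})\qquad(x\notin P).\tag{1}$$
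*This integral is also bounded above and below by positive constants.*

*Proof.* For $0\le u\le1$ we have $\Delta(x+u\Delta(x))=\kappa(u,x)\Delta(x)$, where
$$\kappa(u,x)=1-u+\int_0^uDf(x+u'\Delta(x))\,du'$$
is positive and $C^{r-1}$. For continuous $\beta$, set
$$T\beta(x)=\int_0^1\frac{\beta(x+u\Delta(x))}{\kappa(u,x)}\,du .$$
The integral in (1) equals $T(1/a)(x)$. The last assertion thus holds for any continuous $a>0$. Note also that $T$ preserves the class of functions that are $o(|\Delta|^n)$.

*Formal solution.* Put $n=k-1$ and
$$\mu_{j,l}=\frac1{l!}\int_0^1u^l\kappa(u,\cdot)^{j-1}du .$$
These functions are positive and $C^{r-1}$. For $c\in C^{n-j}$, Taylor's formula gives
$$T(\Delta^jc)=\sum_{l=0}^{n-j}\Delta^{j+l}\mu_{j,l}D^lc+o(|\Delta|^n).$$
For $j<r$, define $c_j,a_j\in C^{r-1-j}$ by
$$c_0=\frac1{\mu_{0,0}},\qquad c_j=-\frac1{\mu_{j,0}}\sum_{l=1}^j\mu_{j-l,l}D^lc_{j-l},$$
$$a_0=\frac1{c_0},\qquad a_j=-a_0\sum_{l=1}^jc_la_{j-l}.$$
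Then $\beta=\sum_{j\le n}\Delta^jc_j$ satisfies
$$T\beta=1+o(|\Delta|^n),\qquad \beta\sum_{j\le n}\Delta^ja_j=1+O(|\Delta|^{n+1}).$$
It therefore suffices to find a continuous $a>0$ such that $a\Delta$ is $C^r$ and
$$a=\sum_{j\le n}\Delta^ja_j+o(|\Delta|^n)\quad\text{for every integer } n<r.\tag{2}$$
Positivity can be arranged afterwards. Since $a=a_0>0$ on $P$, we may replace $a$ by $\chi a+1-\chi$, where $\chi$ is a smooth cutoff equal to $1$ near $P$ and supported in $\{a>0\}$.

*The case $r=\infty$.* Borel's lemma gives a smooth function $A(x,t)$ with Taylor series $\sum a_j(x)t^j$ along $t=0$. Take $a(x)=A(x,\Delta(x))$.

*The case $r<\infty$.* For $b\in C^m(\mathbb R)$ and $\varphi\in C_c^\infty(\mathbb R)$, let
$$H_l[b,\varphi](x,t)=t^l\int b(x+ut)\varphi(u)\,du .$$
This function is $C^{m+l}$. That is clear for $l=0$, and follows by induction from
$$\partial_xH_l[b,\varphi]=-H_{l-1}[b,\varphi'],\qquad \partial_tH_l[b,\varphi]=H_{l-1}[b,\,l\varphi-(u\varphi)'].$$
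These identities hold for smooth $b$ by integration by parts, and for continuous $b$ by locally uniform approximation.

Choose $\varphi$ with integral $1$ and vanishing moments of orders $1,\dots,r-1$. Extend each $a_j$ to $\mathbb R$ with the same regularity, and put
$$a(x)=\sum_{j<r}H_j[a_j,\varphi](x,\Delta(x)).$$
Taylor's formula gives $H_j[a_j,\varphi](x,t)=t^ja_j(x)+o(|t|^{r-1})$, so (2) holds. Finally,
$$a(x)\Delta(x)=\sum_{j<r}H_{j+1}[a_j,\varphi](x,\Delta(x))$$
is $C^r$. ∎

Since $|Y|\asymp|\Delta|$, the field $Y$ has zero $r$-jet on $Z$. Define
$$Y_i=\tau_B(f_i)\,Y\ \text{ on each } B,\qquad Y_i=0\ \text{ on } Z.$$
By the gluing principle these fields are $C^r$, with zero $r$-jet on $Z$. Their flows commute. It remains to construct the path in Proposition 3.

### 2.3. Time coordinates

Fix an integer $k$ with $2\le k\le r$. None of the objects constructed below depends on $k$.

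Let $\psi^t$ be the flow of $Y$. For each $J$, choose $x_J\in J$ and put
$$\pi(t)=\psi^t(x_J),\qquad y(t)=|Y(\pi(t))|.$$
Then $\pi:\mathbb R\to J$ is a $C^{r+1}$ diffeomorphism, possibly decreasing. Since $|D\log y|\le\|DY\|_\infty$, we have
$$y(t+u)\asymp y(t)\ \text{ for bounded } u,\qquad \int_{\mathbb R}y=|J|\le1.\tag{3}$$

Consider the rescaled charts
$$\pi_t(u)=\frac{\pi(t+u)-\pi(t)}{y(t)}.$$
For $1\le j\le k+1$ we have $D^j\pi=(YQ_j)\circ\pi$, where $Q_j$ is a polynomial in $Y,\dots,D^{j-1}Y$. Hence, on bounded $u$-intervals, the $\pi_t$ are uniformly bounded in $C^{k+1}$ and satisfy $|D\pi_t|\asymp1$. Their inverses are uniformly bounded in $C^{k+1}$ on the corresponding images.

Call a function $e$ on $\mathbb R$ **negligible** if $D^je=o(y^{k-1})$ for $0\le j\le k$. By our convention, this is a uniform condition on a family of functions indexed by $J$.

**Lemma 5.** *Let $g$ be a $C^k$ diffeomorphism of $J$ and let $|\tau|\le1$. Write*
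$$\pi^{-1}g\pi(t)=t+\tau+e(t),\qquad v=g-\psi^\tau,$$
*and suppose that $e$ is uniformly bounded.*

(a) *The function $e$ is negligible if and only if $D^jv=o(|Y|^{k-j})$ for $0\le j\le k$.*

(b) *Suppose that $g$ is the restriction of a generator $f_i$. Suppose also that, for some uniform $L\geq1$, every interval of length $L$ contains a point where a uniform bound $e=o(y^{k-1})$ holds. Then $e$ is negligible.*

*Proof.* Fix $t$, and write $x=\pi(t)$ and $y=y(t)$.

(a) Let $\hat v(z)=v(x+yz)/y$, so that $D^j\hat v(0)=y^{j-1}D^jv(x)$. We have
$$\hat v(\pi_t(u))=\pi_t\big(u+\tau+e(t+u)\big)-\pi_t(u+\tau),$$
$$e(t+u)=\pi_t^{-1}\big(\pi_t(u+\tau)+\hat v(\pi_t(u))\big)-\pi_t^{-1}\big(\pi_t(u+\tau)\big).$$
Differentiate up to $k$ times at $u=0$, and use the mean value theorem with the $C^{k+1}$ bounds on $\pi_t^{\pm1}$. This shows that the $k$-jets at $0$ of $\hat v$ and $e(t+\cdot)$ have comparable norms whenever either is uniformly bounded. The two conditions in (a) say that these respective norms are $o(y^{k-1})$.

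(b) For $0\le l\le k$, choose a point $t_l\in[t+2lL,\,t+(2l+1)L]$ as in the hypothesis. The numbers $z_l=\pi_t(t_l-t)$ are uniformly bounded and uniformly separated. By (3),
$$|v(x+yz_l)|\lesssim y\,|e(t_l)|=o(y^k).$$
The functions $f_i-\psi^\tau$, for $|\tau|\le1$, form a compact subset of $C^k([0,1])$. Their $k$-th derivatives thus have a common modulus of continuity. By Taylor's formula, the polynomial
$$\sum_{j=0}^k\frac{y^jD^jv(x)}{j!}z^j$$
is $o(y^k)$ at $z_0,\dots,z_k$. By Lagrange interpolation, all its coefficients are $o(y^k)$. Now apply (a). ∎

Write
$$F=\pi^{-1}f\pi=\mathrm{id}+1+e.$$
The integral in (1), at $x=\pi(t)$, equals $F(t)-t$. Lemmas 4 and 5(b) show that $F-\mathrm{id}\asymp1$ and that $e$ is negligible. Also,
$$DF=\frac{Df\cdot Y}{Y\circ f}\circ\pi\asymp1.$$

### 2.4. Linearization with uniform bounds

For $J\subset B$, write $\tau_i=\tau_B(f_i)$ and $G_i=\pi^{-1}f_i\pi$.

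**Lemma 6.** *There is a $C^r$ diffeomorphism $\Phi$ of $\mathbb R$ such that $G_i(\Phi(t))=\Phi(t+\tau_i)$ for all $i$. The functions $\Phi-\mathrm{id}$, $\log D\Phi$ and $D^j\Phi$, for $1\le j\le k$, are uniformly bounded. Moreover, the functions*
$$E_i(t)=\Phi(t+\tau_i)-\Phi(t)-\tau_i$$
*are negligible.*

*Proof. Step 1: construction.* From (3) and $F-\mathrm{id}\asymp1$ we obtain
$$\sum_{l\ge0}y(F^l(t))\lesssim1.$$
Since $k\ge2$, the function $e$ and the derivatives of $\log DF$ of orders $0,\dots,k-1$ are $O(y)$. Consider the identities
$$F^n-\mathrm{id}-n=\sum_{l<n}e\circ F^l,\qquad \log DF^n=\sum_{l<n}\log DF\circ F^l .$$
Both sums are bounded uniformly in $n\geq0$. Differentiating the second one and inducting on $j$ gives uniform bounds on $D^jF^n$ for $1\le j\le k$.

Set $\Phi_n(t)=F^n(t-n)$. Then $|\Phi_{n+1}(t)-\Phi_n(t)|\lesssim y(t-n-1)$, so $\Phi_n$ converges locally uniformly to a map $\Phi$. By the derivative bounds, it converges in $C^{k-1}_{\rm loc}$. Next,
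$$\log D\Phi_n(t)=\sum_{l=1}^n\log DF\big(\Phi_{n-l}(t-l)\big).$$
Each term converges in $C^{k-1}_{\rm loc}$ as $n\to\infty$, and its derivatives of orders $0,\dots,k-1$ are $O(y(t-l))$. By dominated convergence, $\Phi_n\to\Phi$ in $C^k_{\rm loc}$.

Thus $\Phi$ is a diffeomorphism with the stated bounds, and $F(\Phi(t))=\Phi(t+1)$. Moreover,
$$|\log D\Phi(t)|\lesssim\int_{-\infty}^ty\longrightarrow0\qquad(t\to-\infty).$$

*Step 2: the other generators.* Commutativity gives $\Delta(f_i(x))=f_i(f(x))-f_i(x)$. Since $a$ is continuous and positive, $Y(f_i(x))/Y(x)\to Df_i(p)$ as $x$ tends to an endpoint $p$ of $J$. Hence $DG_i(t)\to1$ as $t\to-\infty$.

The map $\Phi^{-1}G_i\Phi$ commutes with the unit translation. Its derivative is therefore periodic, and it tends to $1$ at $-\infty$. So this map is a translation. The resulting homomorphism $\Gamma\to\mathbb R$ has the same signs as $\tau_B$ and takes the value $1$ at $f_{i(B)}$. It therefore equals $\tau_B$.

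*Step 3: negligibility.* Put
$$E(t)=\Phi(t+1)-\Phi(t)-1=e(\Phi(t)).$$
This is $o(y^{k-1})$, by (3) and the bound on $\Phi-\mathrm{id}$. The definitions give the identity
$$\int_t^{t+1}E_i=\int_t^{t+\tau_i}E .$$
Since $|\tau_i|\le1$, every unit interval contains a point where $E_i=o(y^{k-1})$.

Write $G_i=\mathrm{id}+\tau_i+e_i$, so that $E_i=e_i\circ\Phi$. As $\Phi-\mathrm{id}$ is uniformly bounded, $e_i$ is uniformly bounded and satisfies the hypothesis of Lemma 5(b). Hence $e_i$ is negligible. By the bounds on $\Phi$, so is $E_i$. ∎

### 2.5. Proof of Proposition 3

For $s\in[0,1]$, let $\Phi_s=(1-s)\Phi+s\,\mathrm{id}$. These diffeomorphisms and their inverses satisfy bounds like those on $\Phi$, uniformly in $s$. Define
$$G_{i,s}(t)=\Phi_s\big(\Phi_s^{-1}(t)+\tau_i\big)=t+\tau_i+(1-s)E_i\big(\Phi_s^{-1}(t)\big).\tag{4}$$
Let $f_{i,s}=\pi G_{i,s}\pi^{-1}$ on each $J$, and $f_{i,s}=\mathrm{id}$ on $P$. For each $s$ these maps commute. Also $f_{i,0}=f_i$ and $f_{i,1}=\exp Y_i$.

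The last term in (4) is negligible, uniformly in $s$. Lemma 5(a) gives
$$D^j(f_{i,s}-\exp Y_i)=o(|Y|^{k-j})\quad\text{off }P,\qquad0\le j\le k.\tag{5}$$
By the gluing principle, $f_{i,s}$ is $C^k$ and has the same $k$-jet as $\exp Y_i$ on $P$. Its derivative is positive everywhere, so it is a diffeomorphism.

On each compact subset of $[0,1]\setminus P$, the dependence on $s$ is $C^k$-continuous. Near $P$, the quantities in (5) are small uniformly in $s$. Hence $s\mapsto f_{i,s}$ is continuous in $C^k([0,1])$.

This holds for every integer $k$ with $2\le k\le r$. Proposition 3 and Theorem 1 follow. ∎

## 3. The circle: rational rotation numbers

We prove Theorem 2(a). Changing the basis of $\Gamma$ does not affect either part of Theorem 2.

**Actions whose image has rank at most one.** The image is $H\times\langle g\rangle$, where $H$ is finite and $g$ is trivial or of infinite order. Averaging the metric over $H$ gives a $C^r$ conjugacy from $H$ to a group of rotations. Since $\mathrm{Diff}^r_+(S^1)$ is path-connected, we may assume that $H$ consists of rotations.

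A lift of $g$ then commutes with translation by $1/|H|$, and so does $(1-s)g+s\,\mathrm{id}$. This deforms the action to an action by rotations. It suffices to reduce to this case.

**Extending deformations from an arc.** The abelian group $\Gamma$ preserves a probability measure. The rotation number is therefore a homomorphism, and its kernel $\Gamma_0$ fixes the support of the measure pointwise. The quotient $\Gamma/\Gamma_0$ is cyclic, of finite order $n$. Choose a basis such that
$$\Gamma_0=\langle f_1^n,f_2,\dots,f_d\rangle.$$

Let $p$ be a common fixed point of $\Gamma_0$. Its orbit cuts the circle into arcs $I_l=f_1^l(I)$, for $0\le l<n$. When $n=1$, the arc $I$ is the circle cut open at $p$.

Let $\varrho_s$ be a path of $C^r$ actions of $\Gamma_0$ on $I$, starting at the given action, with constant $r$-jets at the endpoints. For $\gamma\in\Gamma_0$, put $\gamma_s=f_1^l\varrho_s(\gamma)f_1^{-l}$ on $I_l$. Put
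$$f_{1,s}=\begin{cases}f_1&\text{on } I_l,\ l<n-1,\\ \varrho_s(f_1^n)\,f_1^{1-n}&\text{on } I_{n-1}.\end{cases}$$
These maps commute, and $(f_{1,s})^n=(f_1^n)_s$. Their one-sided jets at the cut points do not depend on $s$. They therefore define a path in $\mathcal R_d^r(S^1)$.

**Case 1: at some point, all elements of $\Gamma_0$ have the $r$-jet of the identity.** Take this point as $p$. By commutativity, the same property holds along its orbit. Section 2 deforms the action on $I$ to the trivial action, with constant endpoint jets. The extended path ends at an action with finite image.

**Case 2: there is no such point.** After applying Proposition 3 and extending, we may assume that $\gamma|_I=\psi^{\tau(\gamma)}$ for $\gamma\in\Gamma_0$. Here $\psi$ is a $C^r$ flow on $I$ and $\tau$ is a homomorphism. If $\tau(\Gamma_0)$ is cyclic, the image of $\Gamma$ has rank at most one.

Otherwise $\tau(\Gamma_0)$ is dense. Transport $\psi$ to each $I_l$ by $f_1^l$. At the cut points, the left and right jets of $\psi^t$ agree for $t\in\tau(\Gamma_0)$, hence for all $t$ by continuity. We obtain a continuous one-parameter subgroup of $\mathrm{Diff}^r_+(S^1)$, which commutes with $\Gamma$ by density.

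Extend $\tau$ to a homomorphism $\Gamma\to\mathbb R$. The path of actions $\gamma\mapsto\gamma\,\psi^{-s\tau(\gamma)}$ ends at an action with finite image. ∎

## 4. The circle: an irrational rotation number

We prove Theorem 2(b). Some generator, say $f_1$, has irrational rotation number. Replacing $f_j$ by $f_jf_1$ where necessary, we may assume that every $f_j$ has irrational rotation number $\alpha_j$. Fix lifts, and let $p_{j,n}/q_{j,n}$ be the convergents of $\alpha_j$.

The Denjoy conjugacy of $f_1$ takes the whole action to rotations, because only rotations commute with an irrational rotation.

### 4.1. Averaging metrics

A *metric* is a positive $C^1$ density $\sigma(x)\,dx$. Put
$$g^*\sigma=(\sigma\circ g)\,Dg,\qquad c_g^\sigma=\log\frac{g^*\sigma}{\sigma},\qquad h_\sigma(x)=\frac{\int_0^x\sigma}{\int_0^1\sigma},$$
and
$$N(\sigma)=\Big(\int_0^1\sigma\Big)\max_j\Big\|\frac{Dc^\sigma_{f_j}}{\sigma}\Big\|_\infty=\max_j\big\|D\log D(h_\sigma f_jh_\sigma^{-1})\big\|_\infty .$$
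The function $c_g^\sigma$ and the number $N(\sigma)$ do not depend on the choice of $C^2$ coordinate.

It suffices to construct a $C^1$-continuous path of metrics, parametrized by $[0,1)$ and starting at $1$, along which $N\to0$. Indeed, the conjugated generators then have first derivatives tending to $1$, second derivatives tending to $0$, and constant rotation numbers.

Let $A_{j,n}\sigma$ be the geometric mean of the metrics $(f_j^k)^*\sigma$, for $0\le k<q_{j,n}$, normalized to have mass one. These operators commute and do not depend on the coordinate. For $g\in\Gamma$,
$$c_g^{A_{j,n}\sigma}=\frac1{q_{j,n}}\sum_{k<q_{j,n}}c_g^\sigma\circ f_j^k.\tag{6}$$

**Lemma 7.** *Suppose that $N(\sigma)\le K$. Fix $j$, and write*
$$f=f_j,\qquad q_n=q_{j,n},\qquad \sigma_n=A_{j,n}\sigma,\qquad m(x)=\int_{I_n(x)}\sigma_n .$$
*For $n\ge3$, the following hold with constants depending only on $K$.*

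(a) *$N(\sigma_n)\lesssim N(\sigma)$, and $|c_{f_l}^{\sigma_n}|\lesssim1/q_n$ for every $l$.*

(b) *$m\lesssim1/q_n$, and $\sigma_{n+1}/\sigma_n\asymp1/(q_{n+1}m)$.*

(c) *$|Dm|/\sigma_n\lesssim\sqrt{N(\sigma_n)\,q_nm}$, and $|c_f^{\sigma_n}|\lesssim\sqrt{m/q_n}$.*

*Moreover, for fixed $\sigma$:*

(d) *$N(\sigma_n)\to0$ as $n\to\infty$.*

*Proof.* Normalize $\sigma$ and choose the coordinate so that $\sigma=1$. Write $q=q_n$ and $F=f^q-p_{j,n}$.

*(a) and (b).* By (6) and Denjoy–Koksma, $c_{f_l}^{\sigma_n}$ has oscillation at most $2K/q$. It vanishes somewhere, because $f_l^*\sigma_n$ and $\sigma_n$ have equal mass. This proves the second part of (a). Since $c_f^{\sigma_n}=q^{-1}\log DF$, it also gives $DF\asymp1$.

For each of the arcs $I_{n-1}(x)$ and $I_n(x)$, the first $q$ iterates have disjoint interiors. Thus $\log Df^k$, for $0\le k\le q$, has oscillation at most $K$ on either arc. The same is then true of $\log\sigma_n$.

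The maps $f^k$, for $0\le k<2q$, change $\sigma_n$-lengths by bounded factors. Disjointness and covering therefore give
$$\int_{I_{n-1}(x)}\sigma_n\asymp\frac1q,\qquad m\lesssim\frac1q.$$
Covering and $DF\asymp1$ also give $\sum_{k<q}|f^kI_{n-1}(x)|\asymp1$. Consequently
$$S_n(x):=\sum_{k<q}Df^k(x)\asymp\frac1{|I_{n-1}(x)|}\asymp q\,\sigma_n(x).\tag{7}$$
Combining (7) at level $n+1$ with $m(x)\asymp\sigma_n(x)|I_n(x)|$ proves (b).

Differentiating (6) gives
$$Dc_{f_l}^{\sigma_n}(x)=\frac{S_n(x)}q\int D\log Df_l\,d\nu_{n,x},\qquad \nu_{n,x}=\frac1{S_n(x)}\sum_{k<q}Df^k(x)\,\delta_{f^k(x)}.\tag{8}$$
Since $\nu_{n,x}$ is a probability measure, (7) completes the proof of (a).

*(c).* In the arclength coordinate of $\sigma_n$, we have $Df^k\asymp1$ for $0\le k\le q$. Hence $|D^2F|\lesssim qN(\sigma_n)$ in that coordinate, and $m=|F-\mathrm{id}|$ is a positive periodic $C^2$ function. Such a function satisfies Glaeser's inequality $|Dm|^2\le2m\|D^2m\|_\infty$, by Taylor's formula. This proves the first estimate. Since $|Dm|=|DF-1|$ in that coordinate, it also gives
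$$|c_F^{\sigma_n}|\lesssim\sqrt{qm}.$$

Return to the coordinate in which $\sigma=1$, and put $c=c_f^{\sigma_n}=q^{-1}\log DF$. For $0\le k<q$, commutativity and (7) give
$$|c(f^k(x))-c(x)|=\frac{|\log Df^k(F(x))-\log Df^k(x)|}q\le\frac Kq\int_{I_n(x)}S_n\lesssim m(x).$$
Summing over $k$ yields $c_F^{\sigma_n}=qc+O(qm)$. By (b),
$$|c|\lesssim\sqrt{m/q}+m\lesssim\sqrt{m/q}.$$

*(d).* Let $\nu$ be a weak limit of measures $\nu_{n,x_n}$ along a sequence $n\to\infty$, with arbitrary points $x_n$. The weight of the $k$-th atom is comparable to $|f^kI_{n-1}(x_n)|$. These arcs have disjoint interiors, and their maximal length tends to zero. Hence $\nu$ has a bounded density.

For continuous $\phi$, telescoping gives
$$\int(\phi\circ f\cdot Df-\phi)\,d\nu_{n,x}=\frac{\phi(f^{q_n}(x))Df^{q_n}(x)-\phi(x)}{S_n(x)},$$
which tends to zero uniformly in $x$. Thus the density of $\nu$ is an $f$-invariant function. By ergodicity, $\nu$ is Lebesgue measure. (This is an instance of the Douady–Yoccoz uniqueness of automorphic measures.)

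Since $\int D\log Df_l\,dx=0$, the integral in (8) tends to zero uniformly in $x$. Together with (7), this proves (d). ∎

For $\mathbf n=(n_1,\dots,n_d)$ with all $n_j\ge3$, define
$$\sigma_{\mathbf n}=A_{1,n_1}\cdots A_{d,n_d}1 .$$
From now on, constants depend only on the original action. Applying Lemma 7(a) at most $d$ times bounds $N$ on all partial products, in any order. It also gives
$$N(\sigma_{\mathbf n})\lesssim N(A_{1,n_1}1)\longrightarrow0\qquad(n_1\to\infty).\tag{9}$$
Any of the commuting operators can be applied last. So Lemma 7(a)–(c) applies to $\sigma_{\mathbf n}$ for every $j$, with uniform constants.

### 4.2. Joining consecutive averages

Consecutive averages need not be comparable to each other. We can still join them if we always refine the worst of the current rational approximations.

**Lemma 8.** *Let $i$ be an index $j$ maximizing $\eta_j=|\alpha_j-p_{j,n_j}/q_{j,n_j}|$. Obtain $\mathbf n'$ from $\mathbf n$ by increasing $n_i$ by one, and put*
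$$\varepsilon=\max\{N(\sigma_{\mathbf n}),N(\sigma_{\mathbf n'})\}.$$
*Then $\sigma_{\mathbf n}$ and $\sigma_{\mathbf n'}$ are joined by a $C^1$-continuous path of metrics on which $N\lesssim\sqrt\varepsilon$.*

*Proof.* Since $\varepsilon\lesssim1$, we have $\varepsilon\lesssim\sqrt\varepsilon$. Use the coordinate in which $\sigma_{\mathbf n}=1$, and write $\sigma'=\sigma_{\mathbf n'}$. Abbreviate
$$q_j=q_{j,n_j},\qquad F_j=f_j^{q_j}-p_{j,n_j},\qquad m_j=|F_j-\mathrm{id}|,\qquad Q=\max_jq_j .$$
Lemma 7 gives
$$|\log Df_j|\lesssim1/Q,\qquad|\log Df_j|\lesssim\sqrt{m_j/q_j}.\tag{10}$$

*Step 1: comparison of displacements.* Let $U_j$ be whichever of $F_j^{\pm1}$ moves points to the right. Its translation number is $q_j\eta_j$. By (10), $DU_j^l\asymp1$ for $0\le l\le2Q/q_j$. Hence
$$U_j^l-\mathrm{id}\asymp l\,m_j\qquad(1\le l\le2Q/q_j).$$
The translation number of $U_j^{\lfloor Q/q_j\rfloor}$ is at most $Q\eta_j$. That of $U_i^{\lceil Q/q_i\rceil}$ is at least $Q\eta_i\geq Q\eta_j$. The two maps are simultaneously conjugate to translations, so the first is everywhere at most the second. Therefore
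$$m_j/q_j\lesssim m_i/q_i\qquad\text{for all } j.\tag{11}$$

*Step 2: an auxiliary function.* Write $m=m_i$ and $q=q_i$, and set
$$w=\log(q_{i,n_i+1}\,m),\qquad b=w+\log\sigma'.$$
By Lemma 7(b), $b$ is uniformly bounded. In particular $\int e^{-w}\lesssim1$.

Let $g$ be any generator, and write $\partial u=u\circ g-u$. Since $g$ commutes with $F_i$,
$$\partial w(x)=\log\int_0^1Dg\big(x+t(F_i(x)-x)\big)\,dt .$$
Differentiating gives $|D\partial w|\lesssim\varepsilon$. From (10), (11) and $m\lesssim1/q$, we get
$$|\partial w|\le|\log Dg|+\varepsilon m\lesssim\sqrt{m/q}\lesssim1 .$$
Lemma 7(c) gives $|Dw|\lesssim\sqrt{\varepsilon q/m}$. Thus
$$|D\partial w|\lesssim\varepsilon,\qquad|\partial w|\,|Dw|\lesssim\sqrt\varepsilon.\tag{12}$$
Since $\partial b=\partial w+c_g^{\sigma'}-\log Dg$, we also have
$$|D\partial b|\lesssim\varepsilon(1+e^{-w}).\tag{13}$$

For $\lambda\ge0$, define
$$\Theta_\lambda(z)=\log(1+\lambda e^{-z}),\qquad\theta_\lambda(z)=-\Theta_\lambda'(z)=\frac{\lambda e^{-z}}{1+\lambda e^{-z}}.$$
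We have $|\theta_\lambda'|\le\theta_\lambda\le1$. So a bounded change in $z$ changes $\theta_\lambda(z)$ by a bounded factor. The identity
$$D\partial(\Theta_\lambda\circ w)=\Theta_\lambda'(w\circ g)\,D\partial w+\big(\Theta_\lambda'(w\circ g)-\Theta_\lambda'(w)\big)Dw$$
and (12) now give, uniformly in $\lambda$,
$$|D\partial(\Theta_\lambda\circ w)|\lesssim\sqrt\varepsilon\;\theta_\lambda(w).\tag{14}$$

*Step 3: the path.* Concatenate the following three paths, each with $s\in[0,1]$:
$$\rho=1+se^{-w},\qquad\rho=(1+e^{-w})e^{sb},\qquad\rho=\sigma'\,\frac{1+e^{-w}}{s+e^{-w}}.$$
Their endpoints match, and together they lead from $1$ to $\sigma'$. On all three, $\rho\lesssim1+e^{-w}$, so $\int\rho\lesssim1$. It remains to prove
$$|Dc_g^\rho|\lesssim\sqrt\varepsilon\,\rho,\qquad\text{where } c_g^\rho=\log Dg+\partial\log\rho.$$

On the first path, this follows from (14) and $\rho\ge1$.

On the second, it follows from (13), (14) and $\rho\asymp1+e^{-w}$.

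On the third we may assume $s>0$, since $s=0$ is the end of the second path. Then
$$\log\rho=\log\sigma'+\Theta_1(w)-\Theta_{1/s}(w)-\log s .$$
Using (14) and $\theta_1\le\theta_{1/s}$, we obtain
$$|Dc_g^\rho|\lesssim\varepsilon\sigma'+\sqrt\varepsilon\,\theta_{1/s}(w).$$
Both terms are $\lesssim\sqrt\varepsilon\,\rho$, because $\rho\ge\sigma'$ and
$$\rho=e^b(1+e^{-w})\,\theta_{1/s}(w)\gtrsim\theta_{1/s}(w).$$
This proves the lemma. ∎

### 4.3. Proof of Theorem 2(b)

Join the metric $1$ linearly to $\sigma_{(3,\dots,3)}$. Then apply Lemma 8 repeatedly.

Every $n_j$ tends to infinity. Indeed, some index is chosen infinitely often, and its approximation error tends to zero. If another index were eventually never chosen, its error would remain a fixed positive number, contradicting the rule of choice.

By (9), the successive values of $\varepsilon$ tend to zero. Concatenating all the paths over $[0,1)$ gives a continuous path of metrics along which $N\to0$. The associated diffeomorphisms $h_\sigma$ form the required path of conjugacies. This completes the proof of Theorem 2. ∎
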